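# Optimality of balls in Robin problems: a sharp criterion for thermal insulation and the pointwise Talenti inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bucur, Nahon, Nitsch and Trombetti asked whether a body is always best insulated by concentric balls when heat leaves the surface according to a general law $\Theta$. We prove that this holds for all temperatures and volumes if and only if $\sqrt\Theta$ is convex. In particular it holds for radiation and fails for constant flux. The proof rests on a new Pólya–Szegő principle for energies with a boundary term, which also gives the Robin Faber–Krahn inequality in the whole superhomogeneous range. By a second method we prove the pointwise Talenti inequality for the Robin torsion function in every dimension, also for nonlinear boundary laws. This solves both open problems posed by Alvino, Nitsch and Trombetti.

## 1. Results

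Throughout, $n\ge2$, $B_r$ is the ball of radius $r$ centred at $0$, and $\omega_n=|B_1|$. We put
$$A(r)=n\omega_nr^{n-1},\qquad I(m)=n\omega_n^{1/n}m^{1-1/n}.$$
A *Lipschitz set* is a bounded open set with Lipschitz boundary, not necessarily connected. Surface integrals are taken with respect to $\mathcal H^{n-1}$. For $u\ge0$, the decreasing and Schwarz rearrangements are
$$u^*(m)=\inf\{t\ge0:|\{u>t\}|\le m\},\qquad u^\sharp(x)=u^*(\omega_n|x|^n).$$

### 1.1 A body at fixed temperature

A *law* is a lower semicontinuous nondecreasing function $\Theta:[0,\infty)\to[0,\infty)$ with $\Theta(0)=0$. For $T>0$, a Lipschitz set $\Omega$ and a measurable $K\subset\Omega$, let
$$E(K,\Omega)=\min\Big\{\int_\Omega|\nabla u|^2+\int_{\partial\Omega}\Theta(u):\ u\in H^1(\Omega),\ 0\le u\le T,\ u=T\text{ a.e. on }K\Big\}.$$
Given $0<\rho<R$, the insulation problem is
$$\inf\{E(K,\Omega):\ |K|=|B_\rho|,\ |\Omega|\le|B_R|\}.\tag{1}$$
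We say that *concentric balls are optimal* if (1) equals $\min_{\rho\le r\le R}E(B_\rho,B_r)$.

Bucur, Nahon, Nitsch and Trombetti [BNNT] proved this for convection, $\Theta(t)=\beta t^2$. For general laws they obtained concentric balls when the volume of $\Omega$ is penalized rather than constrained, or when the constraint is not saturated. They asked whether concentric balls always solve (1) under reasonable hypotheses on $\Theta$. Acampora and Cristoforoni [AC] extended the convection case to the $p$-homogeneous energy. To my knowledge the question has otherwise remained open, even for radiation.

**Theorem 1.** *Let $\Theta$ be a law. Concentric balls are optimal for all $T>0$ and all $0<\rho<R$ if and only if $\sqrt\Theta$ is convex. Moreover, for fixed $T$ and $\rho$:*

*(a) If $\sqrt\Theta$ is convex on $[0,T]$, concentric balls are optimal for every $R>\rho$. If also $\Theta>0$ on $(0,T]$, then the temperature $u$ of every optimal pair is radial about some point, and $K$ and $\{u>0\}$ are concentric balls up to null sets.*

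*(b) Suppose that $\Theta$ is $C^2$ on some interval $[T-\delta,T]$, that $\Theta(T)>0$, and that*
$$\Theta''(T)<\frac{2(n-1)}{\rho}<\frac{\Theta'(T)^2}{2\Theta(T)}.\tag{2}$$
*Then for all $R>\rho$ close to $\rho$, a pair of non-concentric balls has less energy than every concentric pair.*

Part (a) applies to every sum $\sum c_jt^{\alpha_j}$ with $c_j>0$ and $\alpha_j\ge2$, because its square root is the Euclidean norm of a vector of nonnegative convex functions. This includes the radiation law $t^5/5+\gamma t^4+2\gamma^2t^3+2\gamma^3t^2$ of [BNNT] and its combinations with convection.

In the normalization $T=\rho=1$ of [BNNT], part (b) applies to the constant flux law $\Theta(t)=ct$ whenever $c>4(n-1)$. It also applies to $ct^\alpha$ for every $0<\alpha<2$ and suitable $c$. Thus convection is exactly the borderline case.

### 1.2 A uniformly heated body

Let $\Omega$ be a Lipschitz set with $|\Omega|=|B_R|$, and consider
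$$-\Delta u=1\ \text{ in }\Omega,\qquad \partial_\nu u+g(u)=0\ \text{ on }\partial\Omega.\tag{3}$$
Let $v$ solve the same problem on $B_R$. For Dirichlet conditions, Talenti's theorem [Ta] gives $u^\sharp\le v$.

For $g(t)=\beta t$, Bucur and Giacomini [BG] proved $\int u\le\int v$. Alvino, Nitsch and Trombetti [ANT] proved $u^\sharp\le v$ for $n=2$. For $n\ge3$ they compared the Lorentz norms $L^{k,1}$ and $L^{2k,2}$ with $k\le n/(n-2)$. Their two open problems concern $n\geq 3$. The first asks whether $u^\sharp\le v$ (see also [LY]), and the second whether the $L^1$ comparison holds for arbitrary sources. Both answers are positive.

**Theorem 2.** *Let $g:[0,\infty)\to[0,\infty)$ vanish exactly at $0$, and let $g^2$ be convex. Then, in every dimension,*
$$u^\sharp\le v\quad\text{in }B_R.$$
*Unless $\Omega$ is a ball, the inequality is strict at every point of $B_R$.*

*Consequently, let $\beta>0$ and $0\le f\in L^2(\Omega)$. If $-\Delta z=f$ in $\Omega$ and $-\Delta\bar z=f^\sharp$ in $B_R$, both with Robin condition of parameter $\beta$, then $\|z\|_{L^1(\Omega)}\le\|\bar z\|_{L^1(B_R)}$.*

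In particular, under convection or radiation, the ball uniquely maximizes the highest temperature and every $L^q$ norm of the temperature.

### 1.3 A Pólya–Szegő principle with boundary energy

For $1<p<\infty$ and $0\le u\in SBV(\mathbb R^n)$, put
$$\mathcal E(u)=\int_{\mathbb R^n}|\nabla u|^p+\int_{J_u}\big(\Theta(u^+)+\Theta(u^-)\big),$$
where $u^-<u^+$ are the traces on the jump set $J_u$. For a bounded $W^{1,p}$ function on a Lipschitz set $\Omega$, extended by zero, this is $\int_\Omega|\nabla u|^p+\int_{\partial\Omega}\Theta(u)$.

Schwarz symmetrization can increase $\mathcal E$. For instance, if $u=2+x_1$ on $B_1\subset\mathbb R^3$, then $u^\sharp\notin H^1(B_1)$. We replace $u^\sharp$ by a radial function cut off at a random radius.

**Theorem 3.** *Let $0\le u\in SBV(\mathbb R^n)$ satisfy $\mathcal E(u)<\infty$, $|\{u>0\}|<\infty$ and $T=\|u\|_\infty\in(0,\infty)$. Let $\Theta$ be a law, positive on $(0,T]$, with $\Theta^{1/p}$ convex on $[0,T]$.*

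*Then there are a probability measure $\pi$ on $[0,T)$ and a nondecreasing $\phi:(0,T]\to(0,T]$ with $\phi(t)\ge t$, such that the radial functions*
$$u_\tau=\phi(u^\sharp)\,\mathbf 1_{\{u^\sharp>\tau\}}$$
*have the following properties.*

*(i) $\int\Theta(u_\tau(x))\,d\pi(\tau)=\Theta(u^\sharp(x))$ for every $x$.*

*(ii) For $\pi$-a.e. $\tau$, $u_\tau$ is a $W^{1,p}$ function on the ball $\{u^\sharp>\tau\}$, and*
$$\int\mathcal E(u_\tau)\,d\pi(\tau)\le\mathcal E(u).$$

*(iii) If equality holds in (ii), then $\{u>0\}$ is a ball $B$ up to a null set, and $u=\ell\mathbf 1_B+w$ with $\ell\in[0,T]$, $0\le w\in W^{1,p}_0(B)$ and $\int|\nabla w^\sharp|^p=\int|\nabla w|^p$.*

Every $u_\tau$ lives on a ball of volume at most $|\{u>0\}|$. This is what allows a volume constraint in place of a penalization.

As a second application, for $\beta>0$ let
$$\lambda_{p,q}(\Omega)=\inf_{u\in W^{1,p}(\Omega)\setminus\{0\}}\frac{\int_\Omega|\nabla u|^p+\beta\int_{\partial\Omega}|u|^p}{\|u\|_{L^q(\Omega)}^p}.$$
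The ball is known to minimize $\lambda_{p,q}$ at fixed volume for $p=q=2$ [Bo, Da], for $q=p$ [BD], and for $p=2$, $1\le q\le2$ [BG]. For $q>p$ I know only of the volume-penalized result of [BG], for $p=2$.

**Corollary 4.** *Let $1<p\le q\le np/(n-1)$. Every Lipschitz set with $|\Omega|=|B_R|$ satisfies $\lambda_{p,q}(\Omega)\ge\lambda_{p,q}(B_R)$, with equality only for balls.*

For $q>np/(n-1)$ the infimum at fixed volume is $0$, as one sees by testing with the indicator of a small spherical component.

## 2. Proof of Theorem 3

Let $U_t=\{u>t\}$, $\mu(t)=|U_t|$ and $M=\mu(0)$. As in the method of Bossel and Daners [Bo, Da], we split the perimeter $P(t)$ of $U_t$ into two parts:
$$P_i(t)=\mathcal H^{n-1}(\partial^*U_t\setminus J_u),\qquad P_e(t)=\mathcal H^{n-1}(\partial^*U_t\cap J_u).$$
By the isoperimetric inequality, $0<I(\mu)\le P=P_i+P_e<\infty$ a.e. on $(0,T)$. The coarea formula [AFP, Theorem 3.40], applied to truncations of $u$, gives
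$$\int_s^tP_i=\int_{\{s<u<t\}}|\nabla u|,\qquad P_e(t)=\mathcal H^{n-1}\big(J_u\cap\{u^-<t<u^+\}\big)\ \text{ for a.e. }t.\tag{4}$$

**Step 1: construction.** The function $\psi=\Theta^{1/p}$ is convex, strictly increasing and absolutely continuous on $[0,T]$. Define $a$, $b$ and $\phi$ on $(0,T]$ by
$$a=\frac{P_i}{P},\qquad b(t)=\exp\Big(-\int_t^T(1-a)\frac{\Theta'}{\Theta}\Big),\qquad \Theta(\phi(t))=\frac{\Theta(t)}{b(t)}.$$
Since $\Theta(t)/\Theta(T)\le b(t)\le1$, the value $\phi(t)\in[t,T]$ is well defined. Both $b$ and $\phi$ are absolutely continuous on each interval $[\varepsilon,T]$. Differentiating gives
$$\Theta(\phi)\,b'=(1-a)\Theta',\qquad(\psi\circ\phi)'=a\,b^{-1/p}\psi'.\tag{5}$$
So $b$ and $\phi$ are nondecreasing, and we extend them to $0$ by continuity.

Because $\psi$ is convex and $\phi(t)\ge t$, we have $(\psi\circ\phi)'(t)\ge\psi'(t)\phi'(t)$ a.e. Hence
$$0\le\phi'\le a\,b^{-1/p}\le b^{-1/p}\frac{P_i}{I(\mu)}.\tag{6}$$

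Let $\pi=b(0)\delta_0+b'(t)\,dt$. Then $\pi([0,t))=b(t)$ for $0<t\le T$. Property (i) is the identity $\Theta(\phi)\,b=\Theta$.

**Step 2: the bulk term.** Let $\chi$ be absolutely continuous on each $[\varepsilon,T]$, with $0\le\chi'\le b^{-1/p}P_i/I(\mu)$. We claim that $V=\chi\circ u^*$ is locally absolutely continuous on $(0,M)$, and that
$$\int_0^Mb(u^*(m))\,I(m)^p\,|V'(m)|^p\,dm\le\int|\nabla u|^p.\tag{7}$$

Put $D(m)=\int_{\{u>u^*(m)\}}|\nabla u|^p$, a nondecreasing function. Let $0<m_1<m_2<M$ and $t_j=u^*(m_j)$. We have $\mu(t)>m_1$ for $t<t_1$, and $|\{t_2<u<t_1\}|\le m_2-m_1$. By (4) and Hölder's inequality,
$$0\le V(m_1)-V(m_2)\le\frac{b(t_2)^{-1/p}}{I(m_1)}\,(m_2-m_1)^{1-1/p}\big(D(m_2)-D(m_1)\big)^{1/p}.$$
Summing over disjoint intervals and using Hölder's inequality again gives local absolute continuity. Letting $m_2\downarrow m_1$ gives $b(u^*)I^p|V'|^p\le D'$ a.e., which proves (7).

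By (6) we may take $\chi=\phi$. At $m=\omega_n|x|^n$ we have $|\nabla\phi(u^\sharp)|(x)=I(m)|V'(m)|$. Therefore, by Fubini's theorem,
$$\int\Big(\int|\nabla u_\tau|^p\Big)d\pi(\tau)=\int_{\{u^\sharp>0\}}b(u^\sharp)\,|\nabla\phi(u^\sharp)|^p\le\int|\nabla u|^p.\tag{8}$$
In particular, for $\pi$-a.e. $\tau$, the bounded function $u_\tau$ belongs to $W^{1,p}(\{u^\sharp>\tau\})$.

**Step 3: the surface term.** The inner trace of $u_\tau$ on the sphere $\partial\{u^\sharp>\tau\}$ is $\phi(\tau')$, where $\tau'=\lim_{m\uparrow\mu(\tau)}u^*(m)\ge\tau$. The set $\{\tau<u<\tau'\}$ is null. By (4) and (6), it follows that $\phi(\tau')=\phi(\tau)$. So the surface energy of $u_\tau$ is $I(\mu(\tau))\Theta(\phi(\tau))$.

The atom of $\pi$ contributes nothing, since $b(0)\Theta(\phi(0))=\Theta(0)=0$. By (5) and (4),
$$\int I(\mu)\,\Theta(\phi)\,d\pi=\int_0^T\frac{I(\mu)}{P}\,P_e\,\Theta'\le\int_0^TP_e\,\Theta'=\int_{J_u}\big(\Theta(u^+)-\Theta(u^-)\big).\tag{9}$$
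Adding (8) and (9) proves (ii).

**Step 4: equality.** Suppose equality holds in (ii). Then (8) and (9) are equalities, and $u^-=0$ $\mathcal H^{n-1}$-a.e. on $J_u$. By (9), $P=I(\mu)$ for a.e. $t$ with $P_e(t)>0$.

Let $\ell=\lim_{m\uparrow M}u^*(m)$. By (4), $P_i=0$ a.e. on $(0,\ell)$. Choose $\chi$ with
$$\chi'=b^{-1/p}\min\{2,P_i/I(\mu)\}\ge\phi'.$$
Then $(\chi\circ u^*)'\le(\phi\circ u^*)'\le0$. Since (7) holds for $\chi$ and is an equality for $\phi$, the function $(\chi-\phi)\circ u^*$ is constant. So the monotone function $\chi-\phi$ is constant on $(\ell,T)$. By (6), this forces $P=I(\mu)$ for a.e. $t$ with $P_i(t)>0$.

Thus almost every $U_t$ is a ball, up to a null set. Taking increasing unions, so is every $U_t$ with $0\le t<T$. Put $B=U_0$.

If $\ell<t<T$, then $\mu(t)<M$, so $\mu(s)>\mu(t)$ for some $s\in(0,t)$. A jump point with $u^-=0$ and $u^+>t$ lies on the boundaries of both balls $U_s$ and $U_t$. These balls are nested and distinct, so there is at most one such point. Hence $P_e=0$ a.e. on $(\ell,T)$, and $w=(u-\ell)_+$ has no jump part. It follows that $w\in W_0^{1,p}(B)$.

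Finally $a=1$ a.e. on $(\ell,T)$, so $b(u^\sharp)=1$ and $\phi(u^\sharp)=u^\sharp$ on $\{u^\sharp>0\}$. Equality in (8) now reads $\int|\nabla w^\sharp|^p=\int|\nabla w|^p$. ∎

## 3. Optimality of balls

### Concentric configurations

Put $Z(r)=\int_\rho^r ds/A(s)$. For any law $\Theta$, the Cauchy–Schwarz inequality along rays gives
$$E(B_\rho,B_r)=\min_{0\le t\le T}\Big\{\frac{(T-t)^2}{Z(r)}+A(r)\Theta(t)\Big\}\quad(r>\rho),\qquad E(B_\rho,B_\rho)=A(\rho)\Theta(T).\tag{10}$$
The radial minimizers are the functions that are harmonic in the shell and whose surface value is a minimizing $t$. By lower semicontinuity in $(r,t)$, the minimum $E_*=\min_{\rho\le r\le R}E(B_\rho,B_r)$ is attained.

Suppose that $\Theta(T)>0$ and that $E_*$ is attained at some $r>\rho$. Then the surface value is less than $T$, because $A(r)\Theta(T)>A(\rho)\Theta(T)$.

### Proof of Theorem 1(a)

Assume first that $\Theta>0$ on $(0,T]$. Let $u$ be admissible for a pair $(K,\Omega)$ in (1), extend it by zero, and apply Theorem 3 with $p=2$.

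We have $u^\sharp=T$ on $B_\rho$ and $\phi(T)=T$. So $\pi$-a.e. $u_\tau$ is admissible for a pair $(B_\rho,B_r)$ with $\rho\le r\le R$. Hence
$$\mathcal E(u)\ge\int\mathcal E(u_\tau)\,d\pi(\tau)\ge E_*.$$
If $\Theta$ vanishes somewhere on $(0,T]$, apply this to the law $(\sqrt{\Theta(t)}+\varepsilon t)^2\ge\Theta(t)$ and let $\varepsilon\to0$.

Now let $\Theta>0$ on $(0,T]$ and $\mathcal E(u)=E_*$. By Theorem 3(iii), $u=\ell\mathbf 1_B+w$ and $\mathcal E(u^\sharp)=\mathcal E(u)=E_*$. Let $r$ be the radius of $B$. If $r=\rho$, then $u=T\mathbf 1_B$ and we are done. Otherwise $u^\sharp$ is harmonic and nonconstant in the shell $\rho<|x|<r$, so $\nabla w^\sharp\ne0$ there.

The Brothers–Ziemer theorem [BZ] states that a compactly supported $0\le w\in H^1(\mathbb R^n)$ is a translate of $w^\sharp$ if $\int|\nabla w|^2=\int|\nabla w^\sharp|^2$ and $\nabla w^\sharp\ne0$ a.e. on $\{0<w^\sharp<\|w\|_\infty\}$. It applies here. The ball $\{w>0\}\subset B$ has radius $r$, so it equals $B$. Thus $u$ is a translate of $u^\sharp$, and $K=\{u=T\}$ up to a null set. ∎

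The same proof applies to all $SBV$ competitors, and therefore to the relaxed problem of [BNNT].

### Proof of Corollary 4

Write $\lambda=\lambda_{p,q}$. Since $q$ is subcritical for $W^{1,p}$, a nonnegative minimizer exists on every Lipschitz set. It is bounded by Moser iteration, the boundary term having the favourable sign. It is nonconstant by the Euler–Lagrange equation.

A dilation by $\kappa>1$ multiplies the gradient term, the boundary term and the denominator by $\kappa^{n-p}$, $\kappa^{n-1}$ and $\kappa^{np/q}$ respectively. As $n-p<n-1\le np/q$, the function $r\mapsto\lambda(B_r)$ is strictly decreasing.

Let $u\ge0$ be a minimizer on $\Omega$, and define $r\le R$ by $|\{u>0\}|=|B_r|$. Apply Theorem 3 with $\Theta(t)=\beta t^p$. By (i), $(u^\sharp)^p=\int u_\tau^p\,d\pi$. Minkowski's inequality in $L^{q/p}$ gives
$$\lambda(B_r)\|u\|_q^p\le\lambda(B_r)\int\|u_\tau\|_q^p\,d\pi\le\int\mathcal E(u_\tau)\,d\pi\le\mathcal E(u)=\lambda(\Omega)\|u\|_q^p.$$
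So $\lambda(\Omega)\ge\lambda(B_r)\ge\lambda(B_R)$. Equality forces $r=R$ and equality in Theorem 3(ii). Then $\Omega$ is a ball, by (iii). ∎

## 4. Symmetry breaking

**Lemma 5.** *Let $r>\rho$, and let $U$ be a radial minimizer for $E(B_\rho,B_r)$ with surface value $\ell\in(0,T)$. Suppose that $\Theta$ has a second order Taylor expansion at $\ell$, with $\Theta''(\ell)<2(n-1)/r$. Then $E(B_\rho,B_r+z)<E(B_\rho,B_r)$ for all small $z\ne0$.*

*Proof.* Continue $U$ beyond $\partial B_r$ as a radial harmonic function. For small $z$ it is admissible for $(B_\rho,B_r+z)$, with energy
$$\Phi(z)=\int_{B_r+z}|\nabla U|^2+\int_{\partial B_r+z}\Theta(U).$$
Replacing $\Theta$ by its Taylor polynomial changes $\Phi$ by $o(|z|^2)$. After this replacement, $\Phi$ is smooth and radial near $0$. Since $\Delta U=0$ and $U''=-(n-1)U'/r$ on $\partial B_r$,
$$\Delta\Phi(0)=\int_{\partial B_r}\Big(\partial_r|\nabla U|^2+\Delta(\Theta(U))\Big)=A(r)\,U'(r)^2\Big(\Theta''(\ell)-\frac{2(n-1)}r\Big)<0.$$
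The claim follows from $\Phi(z)=\Phi(0)+\frac{|z|^2}{2n}\Delta\Phi(0)+o(|z|^2)$. ∎

### Proof of Theorem 1(b)

As in the final remark of [BNNT], take $r=\rho+h$ and $t=T-\Theta'(T)h/2$ in (10). This gives
$$E(B_\rho,B_{\rho+h})\le E(B_\rho,B_\rho)+hA(\rho)\Big(\frac{n-1}\rho\Theta(T)-\frac{\Theta'(T)^2}4\Big)+o(h).$$
The bracket is negative by (2). So, for every $R>\rho$, a best concentric pair has outer radius $r>\rho$ and surface value $\ell<T$.

By (10), $(T-\ell)^2\le Z(R)A(\rho)\Theta(T)$. Thus $r\to\rho$ and $\ell\to T$ as $R\downarrow\rho$. By the first inequality in (2), Lemma 5 applies when $R$ is close to $\rho$. ∎

### Necessity of the convexity of $\sqrt\Theta$

Let $\Theta$ be any law such that $\sqrt\Theta$ is not convex. We find $T,\rho,R$ for which concentric balls are not optimal.

**Case 1: $\Theta$ is not convex.** For some large $h>0$, the function $\Theta(t)+t^2/h$ is not convex on $[0,\infty)$. It is lower semicontinuous and superlinear, so some affine minorant touches it at two points $t_1<t_2$. Write the slope of this minorant as $2T/h$. Then $t_1$ and $t_2$ both attain
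$$e=\min_{t\ge0}\Big\{\Theta(t)+\frac{(T-t)^2}h\Big\}.$$
The function in braces is strictly increasing for $t\ge\max(T,0)$. Hence $0\le t_1<t_2\le T$.

Take $R=\rho+h$. For $\rho\le r\le R$ we have $Z(r)\le h/A(\rho)$ and $A(r)\geq A(\rho)$. So (10) gives $E_*\ge A(\rho)\,e$.

We now use a thicker layer on one hemisphere and a thinner one on the other. Put $h_1=h+\delta$ and $h_2=h-\delta-\delta^2$. For small $\delta>0$ we have $(h_1+h_2)/2<h$, and
$$\frac12\sum_{j=1}^2\Big(\Theta(t_j)+\frac{(T-t_j)^2}{h_j}\Big)=e-\frac{\delta}{2h^2}\big((T-t_1)^2-(T-t_2)^2\big)+O(\delta^2)<e.$$
Choose a smooth map $(H,L):S^{n-1}\to[h_2,h_1]\times[t_1,t_2]$ that equals $(h_1,t_1)$ on one side of an equatorial band and $(h_2,t_2)$ on the other. If the band is thin enough, the spherical means satisfy
$$\langle H\rangle<h,\qquad e':=\big\langle\Theta(L)+(T-L)^2/H\big\rangle<e.$$
In polar coordinates, set
$$\Omega=\{r\theta:0\le r<\rho+H(\theta)\},\qquad u(r\theta)=T-(T-L(\theta))\frac{(r-\rho)_+}{H(\theta)}.$$
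As $\rho\to\infty$, the tangential gradient of $u$ and the slope of $\partial\Omega$ are $O(1/\rho)$. Therefore
$$\frac{|\Omega\setminus B_\rho|}{A(\rho)}\to\langle H\rangle,\qquad \frac1{A(\rho)}\Big(\int_\Omega|\nabla u|^2+\int_{\partial\Omega}\Theta(u)\Big)\to e'.$$
For large $\rho$ we get $|\Omega|<|B_R|$ and $E(B_\rho,\Omega)<E_*$.

**Case 2: $\Theta$ is convex.** Then $\Theta$ has a second order Taylor expansion almost everywhere, and the singular part of its second derivative is nonnegative. So on the interval $\{\Theta>0\}$, in the sense of distributions,
$$(\sqrt\Theta)''\ge\frac{2\Theta\Theta''-\Theta'^2}{4\Theta^{3/2}},$$
where $\Theta''$ is the pointwise second derivative. If the right side were nonnegative a.e., then $\sqrt\Theta$ would be convex on this interval, and hence on $[0,\infty)$.

So there is a point $\ell$ with a second order expansion, $\Theta(\ell)>0$, and $0\le\Theta''(\ell)<k^2/(2\Theta(\ell))$, where $k=\Theta'(\ell)>0$. Fix $R$ with
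$$\Theta''(\ell)<\frac{2(n-1)}R<\frac{k^2}{2\Theta(\ell)}.$$
For $\rho<R$, put $T=\ell+\frac k2A(R)Z(R)$. Let $\Lambda(t)=\Theta(\ell)+k(t-\ell)$, so that $\Lambda\le\Theta$. Replacing $\Theta$ by $\Lambda$ in (10) and minimizing over $t\in\mathbb R$ gives
$$E(B_\rho,B_r)\ge Q(r):=A(r)\Lambda(T)-\frac{k^2}4A(r)^2Z(r).$$
For $r=R$ the minimizing $t$ is $\ell$. So equality holds at $r=R$, with surface value $\ell$.

As $\rho\uparrow R$, uniformly for $r\in[\rho,R]$,
$$Q'(r)=A'\Lambda(T)-\frac{k^2}4\big(A+2AA'Z\big)\ \longrightarrow\ A(R)\Big(\frac{n-1}R\Theta(\ell)-\frac{k^2}4\Big)<0.$$
Hence $E_*=E(B_\rho,B_R)$ for $\rho$ close to $R$, and Lemma 5 gives a strictly better pair. This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

The idea is that a sup-convolution, with one particular parameter, turns the Robin problem into a Dirichlet problem on a set whose volume can be bounded sharply. The volume bound is an Alexandrov–Bakelman–Pucci argument, in the spirit of Cabré's proof of the isoperimetric inequality [Ca] and of sliding paraboloids [Sav]. The fact that sup-convolutions of solutions are subsolutions is familiar from Brunn–Minkowski theory; see [Sal].

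Replace $u,v,g$ by $nu,\ nv,\ ng(\cdot/n)$. Then $-\Delta u=n$, and
$$v(x)=v_0-\frac{|x|^2}2,\qquad v_0=\ell+\frac{R^2}2,\qquad g(\ell)=R.$$

**Preliminaries.** The function $g$ is strictly increasing, unbounded and locally $\frac12$-Hölder. Put $G(t)=\int_0^{|t|}g$. The solution $u$ is the unique minimizer on $H^1(\Omega)$ of the strictly convex coercive functional
$$F_\Omega(\varphi)=\frac12\int_\Omega|\nabla\varphi|^2+\int_{\partial\Omega}G(\varphi)-n\int_\Omega\varphi.$$
Comparing with $|u|$, and with $\min\{u,C-|x|^2/2\}$ for large $C$, gives $0\le u\le C$. Here $C$ depends only on $g$ and on a ball containing $\Omega$.

The function $u$ is smooth in $\Omega$. If $\partial\Omega$ is smooth, then $u\in C^1(\overline\Omega)$. Indeed, its Neumann datum is bounded, so $u$ is Hölder continuous; the datum is then Hölder continuous, and Schauder theory applies.

In Steps 1–4, $\Omega$ is smooth, and we assume only that $|\Omega|\le|B_R|$.

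**Step 1: contact points avoid the boundary.** Choose $s>0$ such that $2/s$ is a subgradient of $g^2$ at $\ell$. For $g(t)=\beta t$ this is $s=1/(\beta R)$. By convexity,
$$t-\frac s2g(t)^2\le c:=\ell-\frac s2R^2\qquad\text{for all }t\ge0.\tag{11}$$
For $y\in\mathbb R^n$ define
$$w(y)=\max_{x\in\overline\Omega}\Big\{u(x)-\frac{|x-y|^2}{2s}\Big\},\qquad W=\{w>c\}.$$
The function $w$ is locally Lipschitz, $\max w=\max u$, and $W$ is open and bounded.

Suppose that the maximum defining $w(y)$ is attained at $x\in\partial\Omega$. The outward normal derivative of the expression in braces is then nonnegative:
$$-g(u(x))-\frac{(x-y)\cdot\nu}s\ge0.$$
So $|x-y|\ge s\,g(u(x))$, and (11) gives $w(y)\le c$. Thus, for $y\in W$, every maximum point lies in $\Omega$.

**Step 2: the volume of $W$.** Let $y\in W$, with maximum point $x$. Then $y=x-s\nabla u(x)$ and $\mathrm{Id}-sD^2u(x)\ge0$. The trace of this matrix is $n(1+s)$.

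For a symmetric matrix $X$, let $\det_+X=\det X$ if $X\ge0$, and $\det_+X=0$ otherwise. The area formula and the arithmetic–geometric mean inequality give
$$|W|\le\int_\Omega{\det}_+(\mathrm{Id}-sD^2u)\le(1+s)^n|B_R|.\tag{12}$$

**Step 3: a Dirichlet comparison on $W$.** Let $y\in W$, with maximum point $x$, and put $\theta=1/(1+s)$. For small $\xi$,
$$w(y+\xi)\ge u(x+\theta\xi)-\frac{|x-y-(1-\theta)\xi|^2}{2s},$$
with equality at $\xi=0$. The Laplacian in $\xi$ of the right side is
$$-n\theta^2-\frac{n(1-\theta)^2}s=-\frac n{1+s}.$$
So $w+|y|^2/(2(1+s))$ has the local sub-mean value property in $W$. Hence $-\Delta w\le n/(1+s)$ weakly in $W$.

We now use Talenti's argument [Ta]. Write $m(t)=|\{w>t\}|=\omega_n\varrho(t)^n$. For $t>c$ and $h>0$, testing with $\min\{(w-t)_+,h\}$ gives
$$\int_{\{t<w<t+h\}}|\nabla w|^2\le\frac{n}{1+s}\,h\,m(t).$$
By the coarea formula and the isoperimetric and Cauchy–Schwarz inequalities,
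$$h^2I(m(t+h))^2\le\big(m(t)-m(t+h)\big)\,\frac n{1+s}\,h\,m(t).$$
Letting $h\downarrow0$ gives $-(\varrho^2)'\ge2(1+s)$ for a.e. $t\in(c,\max w)$.

The function $\varrho$ is nonincreasing, and $\varrho(c)\le(1+s)R$ by (12). Since $v_0=c+(1+s)R^2/2$, we obtain
$$\varrho(t)^2\le\varrho(c)^2-2(1+s)(t-c)\le2(1+s)(v_0-t)\qquad(c\le t<\max w).\tag{13}$$
In particular $\max u\le v_0$.

**Step 4: back to $u$.** For $t<\ell$ we have $|\{u>t\}|\le|B_R|=|\{v>t\}|$.

Let $\ell\le t<\max u$. Then $\{v>t\}=B_r$ with $r=\sqrt{2(v_0-t)}\in(0,R]$. Put $t'=t-sr^2/2$, so that $t'\ge c$ and $v_0-t'=(1+s)r^2/2$. By the definition of $w$,
$$\{u>t\}+B_{sr}\subset\{w>t'\}.$$
The Brunn–Minkowski inequality and (13) give
$$\big(|\{u>t\}|/\omega_n\big)^{1/n}+sr\le\varrho(t')\le(1+s)r.$$
Thus $|\{u>t\}|\le|\{v>t\}|$ for all $t$, which means $u^\sharp\le v$.

**Step 5: Lipschitz sets.** A Lipschitz set $\Omega$ has an exhaustion by smooth open sets $\Omega_k\Subset\Omega$ whose perimeters converge to that of $\Omega$ [Sc]. The surface measures then converge weakly. So $F_{\Omega_k}(\varphi)\to F_\Omega(\varphi)$ for every $\varphi\in C^\infty(\mathbb R^n)$.

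The solutions $u_k$ on $\Omega_k$ are uniformly bounded. So are their Dirichlet integrals, because $F_{\Omega_k}(u_k)\le0$. Along a subsequence, $u_k\to\bar u$ in $C^2_{\rm loc}(\Omega)$, with $\bar u\in H^1(\Omega)\cap L^\infty(\Omega)$.

Let $N$ be an open neighbourhood of $\partial\Omega$. We have $G(u_k)\mathbf 1_{\Omega_k}\to G(\bar u)\mathbf 1_\Omega$ in $L^1$. Lower semicontinuity of the total variation on $N$ gives
$$\int_{\partial\Omega}G(\bar u)\le\liminf_k\int_{\partial\Omega_k}G(u_k)+C|N|^{1/2}.$$
Shrinking $N$, we get, for every smooth $\varphi$,
$$F_\Omega(\bar u)\le\liminf_k F_{\Omega_k}(u_k)\le F_\Omega(\varphi).$$
Since $u$ is an $H^1(\Omega)$ limit of uniformly bounded smooth functions, $\bar u=u$. By Fatou's lemma,
$$|\{u>t\}|\le\liminf_k|\{u_k>t\}|\le|\{v>t\}|.$$

**Step 6: strictness.** Now $\Omega$ is Lipschitz and $|\Omega|=|B_R|$.

Suppose first that $D^2u\not\equiv-\mathrm{Id}$. Then $\int_\Omega\det_+(\mathrm{Id}-sD^2u)<(1+s)^n|B_R|$. Since $\det_+$ is continuous, dominated convergence shows that (12) holds for $u_k$ with a fixed gap when $k$ is large. So (13) holds with $v_0-\eta$ in place of $v_0$, for a fixed $\eta>0$. Steps 4 and 5 then give $u^\sharp\le\max\{v-\eta,\ell\}<v$ in $B_R$.

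Otherwise, $u=C_j-|x-x_j|^2/2$ on each of the finitely many components $\Omega_j$, and
$$(x-x_j)\cdot\nu=g(u)\ge0\quad\text{a.e. on }\partial\Omega_j.$$
Define $R_j>0$ by $C_j=g^{-1}(R_j)+R_j^2/2$. On $\partial\Omega_j$ we have $|x-x_j|\ge g(u)$, and hence $|x-x_j|\ge R_j$.

The field $(x-x_j)/|x-x_j|^n$ is divergence-free away from $x_j$ and has positive flux through $\partial\Omega_j$. So $x_j\in\Omega_j$, and therefore $B_{R_j}+x_j\subset\Omega_j$. In particular $\sum_j R_j^n\le R^n$.

If $\Omega$ is not a ball, then every $R_j<R$. Hence $\max u<v_0$, and for $\ell<t<v_0$,
$$|\{u\ge t\}|\le\omega_n\sum_j\big(R_j^2-2(t-\ell)\big)_+^{n/2}<\omega_n\sum_jR_j^n\Big(1-\frac{2(t-\ell)}{R^2}\Big)^{n/2}\le|\{v>t\}|.$$
Again $u^\sharp<v$ in $B_R$.

**Step 7: arbitrary sources.** Return to the normalization (3), with $g(t)=\beta t$. The functions $z$ and $\bar z$ are nonnegative. By the symmetry of the Robin form and the Hardy–Littlewood inequality,
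$$\int_\Omega z=\int_\Omega fu\le\int_{B_R}f^\sharp u^\sharp\le\int_{B_R}f^\sharp v=\int_{B_R}\bar z.\qquad∎$$

For general sources, the pointwise comparison fails already for $n=2$, and the $L^2$ comparison fails for $n=3$ [ANT, Examples 1 and 2].
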